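\documentclass[letterpaper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}{Assumption}
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\overline{\mathbb{P}}}
\newcommand{\bE}{\overline{\mathbb{E}}}

\title{Large Deviations for Zero-Speed Random Walks\\ in Random Environments on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a nearest neighbor random walk in an i.i.d., uniformly elliptic environment on $\Z^d$, $d\geq 2$. We prove that if the walk has zero speed, then Varadhan's annealed rate function satisfies $H(v)=o(\|v\|)$ at the origin, so that annealed hitting probabilities are subexponential in every direction. No symmetry, weak disorder or central limit theorem is assumed, and the statement is false when $d=1$. The theorem follows from a new criterion: Sznitman's condition $(T)$ holds as soon as it is exponentially unlikely to cross a slab in one direction without backtracking. The main step is to show that every such walk leaves an infinite slab of width $L$ within time $e^{o(L)}$. We also show that the quenched rate function is $o(\|v\|)$ whenever a lattice symmetry forces the speed to vanish.
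\end{abstract}

\section{Introduction, Notation, and Statement of Main Results}

An environment $\w$ assigns to each site $x\in\Z^d$ a probability vector $\w(x,x+\cdot)$ on the steps $\pm e_1,\ldots,\pm e_d$. Let $P$ be a law on environments, with expectation $E_P$. The \emph{quenched} law $P_\w^x$ of the random walk in random environment (RWRE) is that of the Markov chain $X_n$ with $X_0=x$ and transition probabilities $\w$. The \emph{annealed} law is $\P^x(\cdot):=E_P P_\w^x(\cdot)$. The corresponding expectations are $E_\w^x$ and $\E^x$, and we omit the superscript when $x=0$. We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_1$ for the $L^1$ norm. The following assumption is in force throughout the paper.

\begin{asm}\label{asm}
The dimension is $d\geq 2$, the vectors $\w(x,x+\cdot)$ are i.i.d.\ under $P$, and there is a $\kappa>0$ such that $\w(0,\pm e_i)\geq\kappa$ for all $i$, $P$-a.s.
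\end{asm}

For $x\in\Z^d$, $\ell\in S^{d-1}$ and $L>0$, define the stopping times
\begin{gather*}
T_x:=\inf\{n\geq 0: X_n=x\},\qquad S_L^\ell:=\inf\{n\geq 0:(X_n-X_0)\cdot\ell\geq L\},\\
D^\ell:=\inf\{n\geq 0:(X_n-X_0)\cdot\ell<0\}.
\end{gather*}
Sznitman's \emph{condition $(T)$} holds relative to $\ell$ if $\P(S_L^{-\ell'}<S_L^{\ell'})$ decays exponentially in $L$ for every $\ell'$ in a neighborhood of $\ell$. It implies that $X_n/n$ converges a.s.\ to a constant $v_P$ with $v_P\cdot\ell>0$ \cite{sT}.

Several old questions about this model were settled recently. The 0-1 law for directional transience, known for $d=2$ from \cite{zm}, was proved for $d\geq3$ in \cite{oai01}. Together with \cite{sz,zLLN}, it shows that a deterministic velocity $v_P=\lim_{n\ra\infty}X_n/n$ always exists. Directional transience implies $v_P\neq0$ \cite{oaiBal}, and it also implies $(T)$ \cite[Section 8]{rrsw}. These results describe the walks that are transient in some direction. Very little is known in general about the remaining ones, the walks with $v_P=0$. We will study their large deviations, starting from the following theorem.

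\begin{thm}[Varadhan \cite{vLDP}]\label{Varadhan}
There are deterministic, convex, good rate functions $H$ and $h$ on $\R^d$ such that $X_n/n$ satisfies a large deviation principle with rate function $H$ under $\P$, and with rate function $h$ under $P_\w$ for $P$-a.e.\ $\w$.
\end{thm}

When $d=1$, both rate functions were analyzed by Comets, Gantert and Zeitouni \cite{cgz}. For a transient walk they have a corner at the origin, and this remains true in the transient zero-speed regime. Such a walk has no velocity, but traveling against its preferred direction is still exponentially unlikely.

The study of the regularity of $H$ for $d\geq 2$ began with Peterson's thesis \cite{pThesis}, where $H$ is shown to be analytic near $v_P$ for non-nestling laws. Peterson and Zeitouni \cite{pz} and Yilmaz \cite{y} went on to treat laws satisfying $(T)$. All of this work uses regeneration times, which are not available when $v_P=0$. The closest earlier results are those of Ram\'irez, Rolla, Sabot and Weng \cite{rrsw}. They prove that $H$ and $h$ have a conical singularity at the origin for every nestling law with $v_P\neq0$. They also prove that both functions are $o(\|v\|)$ if $X_n/\sqrt n$ satisfies a non-degenerate annealed central limit theorem. Such a limit theorem is known only for special classes of laws, such as balanced or weakly disordered ones.

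Our main theorem determines the first order behavior of $H$ at the origin for every zero-speed law.

\begin{thm}\label{main}
Let Assumption \ref{asm} hold. Then $H(v)=o(\|v\|)$ as $v\ra0$ if and only if condition $(T)$ fails in every direction. In particular,
\[
v_P=0\quad\Longrightarrow\quad \lim_{v\ra0}\frac{H(v)}{\|v\|}=0 .
\]
\end{thm}

\begin{cor}\label{maincor}
Let Assumption \ref{asm} hold.
\begin{enumerate}
\item[(a)] If $v_P=0$, then for every $\e>0$ there is a $C<\infty$ such that $\P(T_x\leq C\|x\|)\geq e^{-\e\|x\|}$ for all $x\in\Z^d$ with $\|x\|$ large enough.
\item[(b)] Whatever the value of $v_P$, the function $H$ is differentiable at $v_P$.
\end{enumerate}
\end{cor}

Theorem \ref{main} comes from a criterion for ballisticity. Let
\[
B_L^\ell:=\{S_L^\ell<D^\ell\}
\]
be the event that the walk crosses a slab of width $L$ without ever dropping below its starting level. We will see that $\beta(\ell):=-\lim_{L\ra\infty}\frac1L\log\P(B_L^\ell)$ exists.

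\begin{thm}\label{criterion}
Let Assumption \ref{asm} hold, and let $\ell\in S^{d-1}$. Then $\beta(\ell)>0$ if and only if condition $(T)$ holds relative to $-\ell$.
\end{thm}

The hypothesis $\beta(\ell)>0$ concerns a single direction, and it says nothing directly about paths that backtrack. It is not clear beforehand that it implies transience in any direction. It is not even clear that $\beta(\ell)$ and $\beta(-\ell)$ cannot both be positive, in which case the walk would stay within distance $C\log n$ of a hyperplane up to time $n$. The next theorem excludes this.

\begin{thm}\label{slab}
Let Assumption \ref{asm} hold, and let $U_L^\ell:=S_L^\ell\wedge S_L^{-\ell}$. For every $\ell\in S^{d-1}$ and $\e>0$ there is a $c>0$ such that, for all $L$ large enough,
\[
\P\left(U_L^\ell>e^{\e L}\right)\leq e^{-cL^d}.
\]
\end{thm}

Our last result concerns the quenched rate function.

\begin{thm}\label{quenched}
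Let Assumption \ref{asm} hold, and suppose that one of the following is true.
\begin{enumerate}
\item[(a)] The law of $\w(0,\cdot)$ is invariant under a group of linear isometries of $\Z^d$ that has no common non-zero fixed vector in $\R^d$.
\item[(b)] For each $\ell\in S^{d-1}$ there is a $b>0$ such that $\limsup_{L\ra\infty}\P(S_{bL}^{\ell}<S_L^{-\ell})>0$.
\end{enumerate}
Then $h(v)=o(\|v\|)$ as $v\ra0$, and $\log P_\w(T_x<\infty)=o(\|x\|)$ as $\|x\|\ra\infty$, $P$-a.s.
\end{thm}

\noindent\textbf{Remarks:}\\
\textbf{1.} Since $v_P\neq0$ implies $(T)$ by \cite{oaiBal,rrsw}, our theorems complete the equivalences
\[
v_P=0\iff H(v)=o(\|v\|),\qquad\qquad v_P\cdot\ell<0\iff\beta(\ell)>0 .
\]
Thus the corner seen in the one-dimensional zero-speed regime has no annealed counterpart when $d\geq2$. Our proofs do not use \cite{oai01,oaiBal,rrsw}, provided that a statement about $v_P$ is read as assuming $X_n/n\ra v_P$ a.s.\\
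\textbf{2.} Ellipticity alone only bounds $U_L^\ell$ by $e^{CL}$ for a large $C$. The power $L^d$ in Theorem \ref{slab} matches the cost of creating a trap with radius of order $L$ in a nestling environment, as in \cite{sSlow}.\\
\textbf{3.} Theorem \ref{quenched}(a) covers, at any strength of disorder, every law for which a lattice symmetry forces $v_P=0$. Invariance under $e\mapsto-e$ is enough. The last conclusion of the theorem says that Zerner's Lyapounov exponent \cite{zLDP} without killing vanishes identically. We do not know whether $h(v)=o(\|v\|)$ for \emph{every} zero-speed law. Corollary \ref{onesided} is what we can prove about $h$ with no further assumption.

\medskip
The idea behind Theorem \ref{slab} is the following. Let $\gamma(\ell)$ be the quenched analogue of $\beta(\ell)$. By subadditivity, the mean quenched cost of crossing a slab of width $2L$ is at least $2\gamma(\ell)L$. On the other hand, the cost is rarely much larger than this, and a \emph{deterministic} site in the middle of the slab can be reached for about half the price. If the walk from that site had a fair chance of leaving the slab at the top, then the second half of the crossing would often be free, and the mean cost would be too small unless $\gamma(\ell)=0$. The walk has to leave on one side or the other, so $\gamma(\ell)$ or $\gamma(-\ell)$ vanishes. The argument needs no control on how far the walk travels sideways during the free half of the crossing.

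Several of the tools are borrowed. The subadditivity argument is the usual one for directed polymers \cite{csy}. The use of many disjoint tubes to get tails of order $e^{-cL^d}$ comes from first passage percolation \cite{k,cz}, and the use of shortcuts to contradict the optimality of a time constant is in the spirit of \cite{vdbk}. The passage from estimates on traps to ballisticity goes back to Sznitman \cite{sSlow,sT}. Quenched crossing probabilities are also central in \cite{oaiBal}, where they are studied in a direction of transience.

The paper is organized as follows. Section \ref{lemmas} introduces the crossing exponents, and Section \ref{tails} bounds the upper tail of the quenched crossing cost. Theorem \ref{slab} is proved in Section \ref{slabs}, and Theorem \ref{criterion} in Section \ref{ballistic}. In Section \ref{rate} we transfer these results to the rate functions.

\section{Introductory Lemmas}\label{lemmas}

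Fix $\ell\in S^{d-1}$. We call $x\cdot\ell$ the \emph{height} of $x$, and we drop $\ell$ from the notation when only one direction is involved. Positive constants $c$ and $C$ may change from line to line. They may depend on $P$, $\ell$ and other fixed parameters, but not on $L$. Let $\chi:=\log(1/\kappa)$, and define the quenched crossing cost
\[
a_L(x):=-\log P_\w^x(B_L),\qquad a_L:=a_L(0).
\]
Some lattice step increases the height by at least $d^{-1/2}$. Repeating this step shows that
\begin{equation}\label{trivial}
0\leq a_L(x)\leq \chi\lceil \sqrt d\,L\rceil .
\end{equation}
On $B_L$, a walk started at $x$ takes all its steps before time $S_L$ from sites of the slab
\[
\Sigma_L(x):=\{y\in\Z^d:0\leq(y-x)\cdot\ell<L\}.
\]
Therefore, if an event is contained in $B_L$ and is determined by the path up to time $S_L$, then its $P^x_\w$-probability depends only on the environment in $\Sigma_L(x)$.

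\begin{lem}\label{subadd}
The limits
\[
\beta(\ell):=-\lim_{L\ra\infty}\frac1L\log\P(B_L)\qquad\text{and}\qquad\gamma(\ell):=\lim_{L\ra\infty}\frac1LE_Pa_L
\]
exist in $[0,\infty)$. Moreover, for every $L>0$,
\begin{equation}\label{fekete}
\P(B_L)\leq e^{-\beta(\ell)L}\qquad\text{and}\qquad E_Pa_L\geq\gamma(\ell)L .
\end{equation}
\end{lem}

\begin{proof}
Let $\mu_\w(y):=P_\w(X_{S_L}=y\,|\,B_L)$. For $L,L'>0$, the strong Markov property gives
\begin{equation}\label{concat}
e^{-a_{L+L'}}\geq e^{-a_L}\sum_{y:\,y\cdot\ell\geq L}\mu_\w(y)e^{-a_{L'}(y)} .
\end{equation}
When $y\cdot\ell\geq L$, the slabs $\Sigma_L(0)$ and $\Sigma_{L'}(y)$ are disjoint, so $a_{L'}(y)$ is independent of $(a_L,\mu_\w)$. Taking expectations in \eqref{concat} gives $\P(B_{L+L'})\geq\P(B_L)\P(B_{L'})$. If we first take logarithms and apply Jensen's inequality to the sum, we get
\[
E_Pa_{L+L'}\leq E_Pa_L+\sum_yE_P[\mu_\w(y)]\,E_P[a_{L'}(y)]=E_Pa_L+E_Pa_{L'} .
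\]
Thus $-\log\P(B_L)$ and $E_Pa_L$ are non-negative subadditive functions of $L$, and by \eqref{trivial} they are bounded on bounded sets. For any such function $f$, the ratio $f(L)/L$ converges to its infimum.
\end{proof}

We will also need a crude way to pass from the start of the walk to later times.

\begin{lem}\label{union}
Let $A$ be a measurable set of paths that is invariant under translations of $\Z^d$. Then, for every $n\geq1$,
\begin{equation}\label{unionbound}
\P\left(\exists i\leq n:(X_{i+k})_{k\geq0}\in A\right)\leq(2n+1)^{d+1}\,\P(A).
\end{equation}
In particular, for every $r>0$,
\begin{equation}\label{climb}
\P\left(\max_{0\leq j\leq k\leq n}(X_k-X_j)\cdot\ell\geq r\right)\leq(2n+1)^{d+1}e^{-\beta(\ell)r}.
\end{equation}
\end{lem}

\begin{proof}
By the quenched Markov property, the left side of \eqref{unionbound} is at most
\[
\sum_{i=0}^n\sum_{\|x\|_1\leq n}E_P\left[P_\w(X_i=x)P_\w^x(A)\right],
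\]
and each term is at most $\P^x(A)=\P(A)$. For \eqref{climb}, suppose that $(X_k-X_j)\cdot\ell\geq r$, and let $i$ be a time in $[j,k]$ at which the height is minimal. The path from time $i$ onward belongs to $B_r$. Now apply \eqref{unionbound} and \eqref{fekete}.
\end{proof}

\section{Upper Tails of the Quenched Crossing Cost}\label{tails}

The event $B_L$ restricts neither the duration of the crossing nor its endpoint. In this section we show that both can be controlled at almost no extra cost, outside a set of environments of probability $e^{-cL^d}$. We write $\gamma=\gamma(\ell)$, and begin with a bound on the mean.

\begin{lem}\label{point}
For every $\e>0$ there exist $z\in\Z^d$ with $z\cdot\ell>0$ and an integer $M\geq\|z\|_1$ such that
\[
E_P\left[-\log P_\w(T_z\leq M)\right]\leq(\gamma+\e)\,z\cdot\ell .
\]
\end{lem}

\begin{proof}
Fix $L$ such that $E_Pa_L\leq(\gamma+\e/4)L$. For an integer $N\geq\lceil\sqrt d\,L\rceil$, let
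\[
\tilde a(x):=-\log P_\w^x(B_L,\,S_L\leq N),\qquad \tilde\mu_\w(x,y):=P_\w^x(X_{S_L}=y\,|\,B_L,\,S_L\leq N).
\]
The variable $\tilde a(0)$ satisfies the bound \eqref{trivial} and decreases to $a_L$ as $N\ra\infty$. We may therefore fix $N$ so that $E_P\tilde a(0)\leq(\gamma+\e/2)L$.

Given $\w$, let $Y_0=0,Y_1,Y_2,\ldots$ be a Markov chain with transition kernel $\tilde\mu_\w$. Denote its expectation by $\tilde E_\w$, and let $\tilde\E:=E_P\tilde E_\w$. Each step of this chain gains height at least $L$ and has $L^1$ norm at most $N$. Hence, along any possible trajectory $y_0,y_1,\ldots$, the slabs $\Sigma_L(y_i)$ are disjoint. Since $\tilde a(y_i)$ and $\tilde\mu_\w(y_i,\cdot)$ depend only on the environment in $\Sigma_L(y_i)$, the increments of $Y$ are i.i.d.\ under $\tilde\E$, and $\tilde\E\,\tilde a(Y_i)=E_P\tilde a(0)$ for all $i$.

Let $m:=\tilde\E Y_1$, and choose $z_k\in\Z^d$ with $\|z_k-km\|_1\leq d$. Then
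\begin{equation}\label{zk}
z_k\cdot\ell\geq kL-d,\qquad \|Y_k-z_k\|_1\leq 2Nk+d,\qquad \tilde\E\|Y_k-z_k\|_1\leq d(N\sqrt k+1).
\end{equation}
The walk hits $z_k$ by time $M_k:=3Nk+d$ if it makes $k$ successive crossings, each of duration at most $N$, and then follows a shortest path to $z_k$. By the strong Markov property and ellipticity,
\[
P_\w(T_{z_k}\leq M_k)\geq\tilde E_\w\exp\left\{-\sum_{i=0}^{k-1}\tilde a(Y_i)-\chi\|Y_k-z_k\|_1\right\}.
\]
Jensen's inequality and \eqref{zk} now give
\[
E_P\left[-\log P_\w(T_{z_k}\leq M_k)\right]\leq(\gamma+\e/2)kL+\chi d(N\sqrt k+1).
\]
For $k$ large, $kL-d$ is positive and the right side is at most $(\gamma+\e)(kL-d)$. Take $z=z_k$ and $M=M_k$ for such a $k$.
\end{proof}

\begin{prop}\label{uppertail}
For every $\e>0$ there exist $c,C>0$ and deterministic sites $x_L\in\Z^d$ with $x_L\cdot\ell\geq L$ such that, for all $L$ large enough, the event
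\[
G_L:=\left\{\w:P_\w\left(T_{x_L}\leq CL,\ T_{x_L}<D\right)\geq e^{-(\gamma+\e)L}\right\}
\]
satisfies $P(G_L^c)\leq e^{-cL^d}$. In particular,
\begin{equation}\label{onG}
P_\w(B_L,\,S_L\leq CL)\geq e^{-(\gamma+\e)L}\qquad\text{for all }\w\in G_L .
\end{equation}
\end{prop}

\begin{proof}
Take $z$ and $M$ from Lemma \ref{point}, applied with $\e/4$ in place of $\e$. Let $k:=\lceil L/(z\cdot\ell)\rceil$ and $x_L:=kz$. Define
\[
\xi(x):=-\log P_\w^x(T_{x+z}\leq M)\qquad\text{and}\qquad R(y):=\sum_{i=0}^{k-1}\xi(y+iz).
\]
Then $0\leq\xi(x)\leq\chi M$, and $\xi(x)$ depends only on the environment within distance $M$ of $x$. Also, $E_PR(y)\leq(\gamma+\e/4)(L+z\cdot\ell)$. If the terms of $R(y)$ are grouped according to the residue of $i$ modulo $2M+1$, then the terms in each group are independent. Hoeffding's inequality, applied to each group, gives
\begin{equation}\label{onetube}
P\left(R(y)>(\gamma+\e/2)L\right)\leq e^{-cL}
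\end{equation}
for all $y$ and all large $L$.

Next, consider the set of starting points
\[
Q_L:=\left\{y\in\Z^d:\ y_i\ell_i\geq0\text{ for }1\leq i\leq d,\quad y\cdot\ell\geq M,\quad\|y\|_1\leq\frac{\e L}{8\chi}\right\}.
\]
For $L$ large, $Q_L$ has at least $cL^d$ points, while at most $CL$ of them lie within distance $2M$ of any given line. Choosing points one at a time, we find a deterministic set $Q_L'\subset Q_L$ of at least $cL^{d-1}$ points such that the lines $y+\R z$, $y\in Q_L'$, are at mutual distance greater than $2M$. The variables $R(y)$, $y\in Q_L'$, are then independent. By \eqref{onetube}, with probability at least $1-e^{-cL^d}$ there is a $y\in Q_L'$ with $R(y)\leq(\gamma+\e/2)L$.

Fix an environment for which such a $y$ exists. Let the walk follow a shortest path from $0$ to $y$. Let it then visit $y+z,\ldots,y+kz$ in turn, using at most $M$ steps for each, and finally follow a shortest path from $y+kz$ to $x_L$. This takes at most $2\|y\|_1+Mk\leq CL$ steps, and has quenched probability at least
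\[
\kappa^{2\|y\|_1}e^{-R(y)}\geq e^{-(\gamma+\e)L}.
\]
The height is non-negative throughout. Indeed, since $y_i\ell_i\geq0$ for all $i$, it is non-decreasing on the first part of the route, and at least $x_L\cdot\ell$ on the last part. On the middle part it is at least $y\cdot\ell-M\geq0$. Thus $\w\in G_L$. Finally, \eqref{onG} holds because $x_L\cdot\ell\geq L$.
\end{proof}

\section{Exit Times from Slabs}\label{slabs}

We now compare the upper bound of Proposition \ref{uppertail} with the lower bound on the mean in \eqref{fekete}. The following proposition is the key step of the paper.

\begin{prop}\label{free}
If $\gamma(\ell)>0$, then for every $b>0$,
\[
\lim_{L\ra\infty}\P\left(S^\ell_{bL}<S_L^{-\ell}\right)=0 .
\]
\end{prop}

\begin{proof}
Let $q_L(x):=P_\w^x(S^\ell_{bL}<S_L^{-\ell})$ and $L':=(1+b)L$. Fix $\e>0$ and $\delta\in(0,1)$, and take $x_L$ and $G_L$ from Proposition \ref{uppertail}.

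Suppose that the walk reaches $x_L$ before time $D$, and that from there it gains height $bL$ before losing height $L$. Since $x_L\cdot\ell\geq L$, it then reaches height $L'$ without visiting a negative height. By the strong Markov property,
\[
P_\w(B_{L'})\geq P_\w(T_{x_L}<D)\,q_L(x_L).
\]
Consequently,
\[
a_{L'}\leq(\gamma+\e)L+\log(1/\delta)\qquad\text{on }G_L\cap\{q_L(x_L)\geq\delta\}.
\]
Also, $a_{L'}\leq(\gamma+\e)L'$ on $G_{L'}$ by \eqref{onG}. Together these two bounds give
\begin{equation}\label{saving}
a_{L'}\leq(\gamma+\e)L'-\gamma bL\,\mathbf 1_{\{q_L(x_L)\geq\delta\}}+\log(1/\delta)\qquad\text{on }G_L\cap G_{L'} .
\end{equation}
The event $G_L\cap G_{L'}$ has probability tending to one, and on its complement $a_{L'}\leq CL$ by \eqref{trivial}. Since $x_L$ is deterministic, $q_L(x_L)$ has the same law as $q_L(0)$. Taking expectations in \eqref{saving} and recalling \eqref{fekete}, we obtain
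\[
\gamma L'\leq E_Pa_{L'}\leq(\gamma+\e)L'-\gamma bL\,P(q_L(0)\geq\delta)+o(L).
\]
Note that no independence between $q_L(x_L)$ and the events $G_L$, $G_{L'}$ was used. Dividing by $L$,
\[
\limsup_{L\ra\infty}P(q_L(0)\geq\delta)\leq\frac{\e(1+b)}{\gamma b}.
\]
The left side does not depend on $\e$, so it is zero. Thus $q_L(0)\ra0$ in $P$-probability, and the proposition follows by bounded convergence.
\end{proof}

\begin{cor}\label{oneiszero}
For every $\ell\in S^{d-1}$, at least one of $\gamma(\ell)$ and $\gamma(-\ell)$ is zero.
\end{cor}

\begin{proof}
Uniform ellipticity implies that $U_L^\ell<\infty$ a.s. Hence $\P(S_L^\ell<S_L^{-\ell})+\P(S_L^{-\ell}<S_L^{\ell})=1$ for all $L$. If both exponents were positive, both terms would tend to zero by Proposition \ref{free}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{slab}}]
Since $U_L^\ell=U_L^{-\ell}$, Corollary \ref{oneiszero} allows us to assume that $\gamma(\ell)=0$. Apply Proposition \ref{uppertail} with $\e/8$ in place of $\e$ and $2L$ in place of $L$, and let $t_L:=\lceil2CL\rceil$, with $C$ the constant of that proposition. Call a site $x$ \emph{good} if
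\[
P_\w^x(S_{2L}\leq t_L)\geq e^{-\e L/4}.
\]
By \eqref{onG} and a union bound, the probability that some site with $\|x\|_1\leq e^{\e L}$ is not good is at most
\begin{equation}\label{allgood}
(2e^{\e L}+1)^de^{-cL^d}\leq e^{-cL^d/2}
\end{equation}
for all large $L$. Here we have used that $d\geq2$.

Suppose that all of these sites are good. The walk visits no other sites up to time $e^{\e L}$. Divide this period into blocks of $t_L$ steps. If the walk has not left the slab $\{|x\cdot\ell|<L\}$ at the start of a block, then it leaves during that block with conditional probability at least $e^{-\e L/4}$. Therefore, for $L$ large,
\[
P_\w\left(U_L>e^{\e L}\right)\leq\left(1-e^{-\e L/4}\right)^{\lfloor e^{\e L}/t_L\rfloor}\leq\exp\left\{-e^{\e L/2}\right\}.
\]
Combined with \eqref{allgood}, this proves the theorem.
\end{proof}

\section{A Criterion for Ballisticity}\label{ballistic}

We will use the polynomial criterion of Berger, Drewitz and Ram\'irez, together with the theorem of Guerra and Ram\'irez that conditions $(T')$ and $(T)$ are equivalent. The following weak form is enough for us. (See \cite{cr} for the formulation with centered boxes.)

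\begin{thm}[\cite{bdr,gr}]\label{poly}
Let Assumption \ref{asm} hold. Let $u\in S^{d-1}$, let $\mathcal R$ be a rotation with $\mathcal Re_1=u$, and let $\zeta_L$ be the exit time from the box $\mathcal R\left((-L,L)\times(-L^3,L^3)^{d-1}\right)$. Suppose that for every $m\geq1$ we have $\P(X_{\zeta_L}\cdot u<L)\leq L^{-m}$ for all $L$ large enough. Then condition $(T)$ holds relative to $u$.
\end{thm}

\begin{proof}[\textbf{Proof of Theorem \ref{criterion}}]
We have $B_L^\ell\subset\{S_L^\ell<S_L^{-\ell}\}$. Thus $(T)$ relative to $-\ell$ implies that $\beta(\ell)>0$.

Conversely, suppose that $\beta(\ell)>0$. Fix $m\geq1$, and for $L$ large let
\[
K:=\frac{m+2d+3}{\beta(\ell)},\qquad r:=K\log L,\qquad n:=\lfloor L^2\rfloor .
\]
Define the events
\begin{align*}
F_1&:=\left\{(X_k-X_j)\cdot\ell<r\text{ for all }0\leq j\leq k\leq n\right\},\\
F_2&:=\left\{\max_{0\leq k\leq\sqrt L}|(X_{i+k}-X_i)\cdot\ell|\geq r\text{ for all }0\leq i\leq n\right\}.
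\end{align*}
By \eqref{climb}, $\P(F_1^c)\leq CL^{2d+2}e^{-\beta(\ell)r}=CL^{-m-1}$. Theorem \ref{slab} with $\e=1/(2K)$ gives $\P(U_r>\sqrt L)\leq e^{-cr^d}$. Hence, by \eqref{unionbound},
\[
\P(F_2^c)\leq CL^{2d+2}e^{-c(K\log L)^d}.
\]
Since $d\geq2$, this decays faster than any power of $L$. Thus $\P(F_1\cap F_2)\geq1-L^{-m}$ for all large $L$.

Let $\sigma_0:=0$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which the height differs from $X_{\sigma_j}\cdot\ell$ by at least $r$. Let $J:=\lceil L/r\rceil$, so that $J\sqrt L\leq n$ for $L$ large. On $F_2$ we get by induction that $\sigma_j\leq j\sqrt L$ for all $j\leq J$. On $F_1\cap F_2$, each of the first $J$ changes of height must be downward, and so $X_{\sigma_J}\cdot\ell\leq-L$. Moreover, up to time $n$ the height stays below $r<L$, and the walk stays within distance $L^2$ of the origin. Therefore, on $F_1\cap F_2$, the walk leaves the box of Theorem \ref{poly} with $u=-\ell$ at a point $x$ with $x\cdot u\geq L$. Since $m$ was arbitrary, $(T)$ holds relative to $-\ell$.
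\end{proof}

\section{Differentiability of the Rate Functions}\label{rate}

For $F=H$ or $F=h$, define the closed convex set
\[
\mathcal K_F:=\{\theta\in\R^d:F(v)\geq\theta\cdot v\text{ for all }v\in\R^d\}.
\]
It contains the origin because $F\geq0$. Uniform ellipticity implies that $F(v)\leq\chi$ when $\|v\|_1<1$. At each such $v$ the convex function $F$ therefore has a subgradient, and it is differentiable at $v$ if that subgradient is unique \cite[Theorems 23.4 and 25.1]{r}.

\begin{lem}\label{convex}
$F(v)=o(\|v\|)$ as $v\ra0$ if and only if $\mathcal K_F=\{0\}$.
\end{lem}

\begin{proof}
If $\theta\in\mathcal K_F$, then $F(t\theta)\geq t\|\theta\|^2$ for all $t>0$. So $F(v)=o(\|v\|)$ forces $\theta=0$. Conversely, suppose that $\mathcal K_F=\{0\}$. Any subgradient $\theta$ at the origin satisfies $F(v)\geq F(0)+\theta\cdot v\geq\theta\cdot v$, so it is zero. Thus $F$ is differentiable at the origin with gradient zero, and $F(0)=\inf F=0$.
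\end{proof}

The next lemma relates the sets $\mathcal K_H$ and $\mathcal K_h$ to the crossing exponents.

\begin{lem}\label{radial}
Let $\ell\in S^{d-1}$ and $t>0$. Then $t\ell\in\mathcal K_H$ if and only if $t\leq\beta(\ell)$. If $t\ell\in\mathcal K_h$, then $t\leq\gamma(\ell)$.
\end{lem}

\begin{proof}
By \eqref{climb}, $\P(X_n\cdot\ell>sn)\leq(2n+1)^{d+1}e^{-\beta(\ell)sn}$ for all $s>0$. The large deviation lower bound then gives $H(v)\geq\beta(\ell)s$ whenever $v\cdot\ell>s$. Since also $H\geq0$, we have $t\ell\in\mathcal K_H$ for all $t\leq\beta(\ell)$.

Now suppose that $t\ell\in\mathcal K_H$. Since $X_n/n$ is bounded, Varadhan's Lemma \cite[Theorem 4.3.1]{dz} gives
\begin{equation}\label{mgf}
\lim_{n\ra\infty}\frac1n\log\E e^{tX_n\cdot\ell}=\sup_v\{tv\cdot\ell-H(v)\}\leq0 .
\end{equation}
Fix $L$ and $N$. Joining $k$ crossings of duration at most $N$, as in the proof of Lemma \ref{subadd}, and then using Chebychev's inequality and \eqref{mgf}, we get
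\[
\P(B_L,\,S_L\leq N)^k\leq\P(S_{kL}\leq Nk)\leq e^{-tkL}\sum_{n\leq Nk}\E e^{tX_n\cdot\ell}\leq e^{-tkL+o(k)} .
\]
Letting $k\ra\infty$ and then $N\ra\infty$ shows that $\P(B_L)\leq e^{-tL}$. Hence $t\leq\beta(\ell)$.

Finally, suppose that $t\ell\in\mathcal K_h$, and let $\e>0$. The quenched version of \eqref{mgf} holds $P$-a.s. Also, by Proposition \ref{uppertail} and the Borel-Cantelli Lemma, $P$-a.s.\ $G_L$ occurs for all large integers $L$. For these $L$, \eqref{onG} gives
\[
e^{-(\gamma(\ell)+\e)L}\leq P_\w(S_L\leq CL)\leq e^{-tL}\sum_{n\leq CL}E_\w e^{tX_n\cdot\ell}\leq e^{-tL+o(L)} .
\]
Thus $t\leq\gamma(\ell)+\e$, and $\e$ was arbitrary.
\end{proof}

\subsection{The Annealed Rate Function}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
By Lemmas \ref{convex} and \ref{radial}, $H(v)=o(\|v\|)$ if and only if $\beta(\ell)=0$ for all $\ell$. By Theorem \ref{criterion}, this is the case if and only if $(T)$ fails in every direction. The last statement of the theorem follows because $(T)$ implies $v_P\neq0$ \cite{sT}.
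\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{maincor}}]
(a) Let $\eta>0$. By Theorem \ref{main}, there is a $\delta\in(0,1)$ such that $H\leq\eta\delta$ on the sphere of radius $\delta$. Choose finitely many points $v_j$ on this sphere so that every point of the sphere is within distance $\eta\delta$ of one of them. By the large deviation lower bound, for all large $n$ and all $j$,
\[
\P(\|X_n-nv_j\|<\eta\delta n)\geq e^{-2\eta\delta n}.
\]
Given $x$, let $n:=\lceil\|x\|/\delta\rceil$, and choose $v_j$ within distance $\eta\delta$ of $\delta x/\|x\|$. On the above event, $\|X_n-x\|_1\leq\sqrt d\,(2\eta\delta n+1)$. If the walk then follows a shortest path to $x$, we obtain
\[
\P\left(T_x\leq n+\sqrt d\,(2\eta\delta n+1)\right)\geq\exp\left\{-2\eta\delta n-\chi\sqrt d\,(2\eta\delta n+1)\right\}.
\]
Since $\delta n\leq\|x\|+1$, the claim follows by taking $\eta$ small enough.

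(b) If $v_P=0$, this is contained in Theorem \ref{main}. If $v_P\neq0$, we use regeneration times as in \cite{pThesis,y}. After relabeling the axes, we may assume that $v_P\cdot e_1>0$. Let $\tau_1<\tau_2<\cdots$ be the times $n\geq1$ such that $X_j\cdot e_1<X_n\cdot e_1\leq X_k\cdot e_1$ whenever $j<n\leq k$, and let $\tau_0:=0$. By \cite{sz}, $p:=\P(D^{e_1}=\infty)>0$, and the increments of $(X_{\tau_k},\tau_k)$ are i.i.d.\ under $\bP:=\P(\,\cdot\,|\,D^{e_1}=\infty)$. Also, $\bE X_{\tau_1}\cdot e_1<\infty$ by \cite[Lemma 3.2.5]{zRWRE}. Since $v_P\cdot e_1>0$, the law of large numbers then gives $\bE\tau_1<\infty$ and $\bE X_{\tau_1}=v_P\,\bE\tau_1$.

We have $H(v_P)=0$, and $\|v_P\|_1<1$ by uniform ellipticity. It is enough to show that every subgradient $\theta$ of $H$ at $v_P$ is zero. Let $\lambda:=\theta\cdot v_P$. As in \eqref{mgf}, $\E e^{\theta\cdot X_n}\leq e^{\lambda n+o(n)}$. Hence, for every $\lambda'>\lambda$,
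\[
\sum_{k\geq1}\left(\bE e^{\theta\cdot X_{\tau_1}-\lambda'\tau_1}\right)^k\leq\frac1p\sum_{n\geq1}\E e^{\theta\cdot X_n-\lambda'n}<\infty .
\]
By monotone convergence, $Z:=\theta\cdot X_{\tau_1}-\lambda\tau_1$ satisfies $\bE e^Z\leq1$. But $\bE Z=0$, so $Z=0$ a.s.\ by the equality case of Jensen's inequality. Ellipticity and independence imply that $(X_{\tau_1},\tau_1)$ takes each of the values $(e_1,1)$ and $(e_1\pm e_j,2)$, $2\leq j\leq d$, with positive probability. Thus $\theta_1=\lambda$ and $\theta_1\pm\theta_j=2\lambda$, which forces $\theta=0$.
\end{proof}

\subsection{The Quenched Rate Function}

Lemma \ref{radial} and Corollary \ref{oneiszero} have the following immediate consequence.

\begin{cor}\label{onesided}
Let Assumption \ref{asm} hold. If $\theta\in\mathcal K_h$ and $-s\theta\in\mathcal K_h$ for some $s>0$, then $\theta=0$.
\end{cor}

\begin{proof}[\textbf{Proof of Theorem \ref{quenched}}]
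We first show that $\mathcal K_h=\{0\}$. In case (b), Proposition \ref{free} gives $\gamma(\ell)=0$ for all $\ell$, and Lemma \ref{radial} applies.

In case (a), let $\Gamma$ be the group. It is finite and has at least two elements. Since $h$ is determined by the law $P$, it is invariant under $\Gamma$, and so is $\mathcal K_h$. Let $\theta\in\mathcal K_h$. The vector $\sum_{g\in\Gamma}g\theta$ is fixed by $\Gamma$, so it is zero. By convexity,
\[
-\frac{\theta}{|\Gamma|-1}=\frac1{|\Gamma|-1}\sum_{g\in\Gamma,\ g\neq\mathrm{id}}g\theta\ \in\ \mathcal K_h .
\]
Corollary \ref{onesided} then gives $\theta=0$.

In both cases, $h(v)=o(\|v\|)$ by Lemma \ref{convex}. The proof of Corollary \ref{maincor}(a) used only this property of the rate function, the large deviation lower bound and uniform ellipticity. It therefore applies to $P_\w$ for $P$-a.e.\ $\w$, and gives $\log P_\w(T_x<\infty)=o(\|x\|)$.
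\end{proof}

\end{document}
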